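\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\renewcommand{\P}{\mathsf P}
\newcommand{\R}{\mathsf R}
\newcommand{\Lat}{\mathsf Z}
\newcommand{\W}{\mathsf W}
\newcommand{\Semi}{\mathsf S}
\newcommand{\Sine}{\mathsf{Sine}_\beta}
\newcommand{\Poi}{\mathsf{Poi}}
\newcommand{\ent}{\mathsf{Ent}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F_\beta}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\CBE}{\mathrm{C}\beta\mathrm{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The infinite Dyson model as a gradient flow]{The infinite Dyson model on stationary point processes: Gradient flow, convexity of the free energy and relaxation to $\mathrm{Sine}_\beta$}
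\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\beta>0$ we identify infinite Dyson Brownian motion, acting on stationary point processes, as the gradient flow of the renormalised free energy of the log-gas. The gradient flow is understood as an Evolution Variational Inequality for the Wasserstein distance per unit length of Erbar, Huesmann, Jalowy and M\"uller. We deduce that the free energy converges to that of $\mathrm{Sine}_\beta$, at a rate governed by the number variance of the initial law. From the lattice the rate is $1/t$, and this is optimal up to logarithms. Moreover, the dynamics exists for every stationary ergodic initial law of unit intensity, with no condition on moments, mixing or energy, and always converges to $\mathrm{Sine}_\beta$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The law of a Langevin diffusion is a curve of steepest descent of the free energy in Wasserstein space. Erbar, Huesmann, Jalowy and M\"uller \cite{EHJM} carried this picture over to stationary point processes. They introduced a transport distance per unit volume and proved that independent Brownian particles follow the gradient flow of the specific entropy. They expected the same for interacting particles and singled out the one-dimensional log-gas, whose free energy was known to have convexity properties \cite{EHL}. Its interaction is singular at the origin and not integrable at infinity, and a gradient flow description of its dynamics in the stationary setting has been missing; see also the discussion after Theorem 1.5 in \cite{HM}.

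In this work we give such a description at all temperatures. We then use it to settle the long-time behaviour of the infinite Dyson model for stationary initial laws. We begin with the setting and the results.

\subsection{The Dyson model with stationary initial law}

Let $\xi$ be a stationary point process on $\IR$, possibly with multiple points, and put $N_r=\xi([0,r])$. We denote by $\cP$ the set of stationary laws under which $N_r/r\to1$ almost surely. It contains all ergodic laws of unit intensity, such as the Poisson process $\Poi$ and the uniformly shifted lattice $\Lat$.

Label the points increasingly. Under the Palm measure the \emph{gaps} $g_i=x_{i+1}-x_i$, $i\in\IZ$, form a stationary sequence, and its law determines the law of $\xi$. It therefore suffices to describe how the gaps evolve.

Fix $\beta>0$ and independent standard Brownian motions $(B_i)_{i\in\IZ}$, independent of the initial gaps. For a finite interval $I\subset\IZ$, Dyson Brownian motion is the ordered solution of
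\begin{equation}\label{eq:dyson}
dx_i=\beta\sum_{j\in I\setminus\{i\}}\frac{dt}{x_i-x_j}+\sqrt2\,dB_i,\qquad i\in I .
\end{equation}
We write $g^I$ for its gaps. The corresponding equation for the gaps of infinitely many particles is
\begin{equation}\label{eq:gaps}
dg_i=\beta\Big(\frac2{g_i}-\sum_{j\ne i,i+1}\frac{g_i}{(x_{i+1}-x_j)(x_i-x_j)}\Big)dt+\sqrt2\,d(B_{i+1}-B_i),\qquad i\in\IZ .
\end{equation}
Solutions are required to be continuous and non-negative, with $1/g_i$ and the series locally integrable in time.

\begin{thm}\label{thm:dyn}
Let $\beta>0$ and let $g(0)$ be the gap sequence of $\P\in\cP$. As $I\uparrow\IZ$, the gaps $g^I$ decrease to a solution $g$ of \eqref{eq:gaps}. It is the only solution with $\IE g_i(t)=1$ for all $i$ and $t$. For each $t$, $g(t)$ is the gap sequence of a law $\Semi_t\P\in\cP$, and $(\Semi_t)_{t\ge0}$ is a semigroup.
\end{thm}

\subsection{Free energy, displacement convexity and gradient flow}

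The distance of \cite{EHJM} is given by
\[
\W_2^2(\P,\R)=\inf\IE\int_{[0,1]\times\IR}|x-y|^2\,\mathsf q(dx,dy)\in[0,\infty],
\]
where $\mathsf q$ runs over the stationary random couplings of $\xi\sim\P$ and $\eta\sim\R$. The joint law of $\xi$ and $\eta$ is part of the optimisation. The specific entropy is $\cE(\P)=\lim_{r\to\infty} r^{-1}\ent(\P_{[0,r]}|\Poi_{[0,r]})$.

Let $V_\P(r)$ be the variance of $N_r$ under $\P$. The lattice has $V_\Lat(r)=\{r\}(1-\{r\})$, where $\{r\}$ is the fractional part. This is the least variance of an integer-valued random variable with mean $r$. We define the \emph{renormalised energy} and the \emph{free energy} by
\begin{equation}\label{eq:energy}
\cW(\P)=\frac12\int_0^\infty\frac{V_\P(r)-V_\Lat(r)}{r^2}\,dr\in[0,\infty],\qquad \cF=\cE+\beta\,\cW .
\end{equation}
Thus $\cW$ is the logarithmic energy per unit length in a neutralising background, normalised to vanish at the lattice. For a hyperuniform process whose pair correlation $\rho_2$ tends to $1$ fast enough, integration by parts gives the familiar expression $-\int_0^\infty(\rho_2(r)-1)\log r\,dr$ of \cite{BS,Le16}, up to an additive constant. On periodic configurations one finds the formula of \cite{SS}, see \eqref{eq:periodic}. We work with \eqref{eq:energy} throughout. The formulation by electric fields in \cite{SS,LS} is not used, and we do not compare the two in general.

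Our first main result is the Evolution Variational Inequality (EVI).

\begin{thm}\label{thm:EVI}
Let $\beta>0$ and $\P,\R\in\cP$ with $\W_2(\P,\R)<\infty$ and $\cF(\R)<\infty$. Then for all $t>0$
\begin{equation}\label{eq:EVI}
\W_2^2(\Semi_t\P,\R)-\W_2^2(\P,\R)\le 2t\,\big[\cF(\R)-\cF(\Semi_t\P)\big].
\end{equation}
\end{thm}

Let $|\partial\cF|(\P)=\limsup_{\W_2(\P,\R)\to0}(\cF(\P)-\cF(\R))_+/\W_2(\P,\R)$ be the slope of the free energy.

\begin{cor}\label{cor:convex}
Let $\P,\R\in\cP$ with $\W_2(\P,\R)<\infty$.
\begin{enumerate}
\item The map $t\mapsto\cF(\Semi_t\P)$ is non-increasing, and $\W_2(\Semi_t\P,\Semi_t\R)\le\W_2(\P,\R)$.
\item $\cF$ is convex along the geodesic induced by any optimal matching of $\P$ and $\R$. If $\cF(\P)<\infty$, the HWI inequality $\cF(\P)-\cF(\R)\le\W_2(\P,\R)\,|\partial\cF|(\P)$ holds.
\end{enumerate}
\end{cor}

\subsection{Relaxation to equilibrium}

Let $\Sine$ be the bulk limit of the $\beta$-ensembles \cite{VV,KS}, scaled to unit intensity. An EVI by itself gives convergence only for initial laws at finite distance from the minimiser. This is very restrictive here, since even $\W_2(\Lat,\Sine)=\infty$. Our second main result has no such assumption.

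\begin{thm}\label{thm:rate}
For every $\beta>0$,
\[
\min_{\cP}\cF=\cF(\Sine)=f_\beta:=\log\Gamma\big(1+\tfrac\beta2\big)-\tfrac\beta2\log\tfrac\beta2+\tfrac\beta2 ,
\]
and there is a constant $C_\beta$ such that for all $\P\in\cP$ and $t\ge2$
\begin{equation}\label{eq:rate}
0\le\cF(\Semi_t\P)-\cF(\Sine)\le C_\beta\Big(\frac{\log^2t}{t}+\int_t^\infty\frac{V_\P(r)}{r^2}\,dr\Big).
\end{equation}
For $\P=\Lat$, the excess free energy is not $O(t^{-1}(\log t)^{-2-\varepsilon})$ for any $\varepsilon>0$.
\end{thm}

In particular, the free energy converges to its minimum from every initial law of finite energy. Only large scales enter \eqref{eq:rate}, so the initial entropy and the energy at small scales may be infinite. The rate is $t^{\alpha-1}$ if $V_\P(r)=O(r^\alpha)$ with $0<\alpha<1$. It is $t^{-1}\log^2t$ from the lattice, or from $\mathsf{Sine}_{\beta'}$ at another temperature. We do not determine the correct power of the logarithm.

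For $\Poi$ the right-hand side of \eqref{eq:rate} is infinite. Convergence still holds, and indeed it holds for all initial laws.

\begin{thm}\label{thm:ergodic}
Let $\beta>0$ and $\P\in\cP$. Couple the gap sequences $g(0)$ of $\P$ and $g'(0)$ of $\Sine$ in any jointly stationary way, and let them evolve with the same Brownian motions. Then $g'(t)$ is the gap sequence of $\Sine$ for all $t$, and
\[
\IE|g_0(t)-g_0'(t)|\downarrow0\qquad\text{as }t\to\infty .
\]
In particular, $\Semi_t\P\to\Sine$ weakly, and $\Sine$ is the only invariant law and the only minimiser of $\cF$ in $\cP$.
\end{thm}

This is the counterpart for the log-gas of the classical convergence of independent particles to the Poisson process \cite{St}. Ergodic laws of other intensities are covered by Brownian scaling.

\medskip
We comment on the proofs. Restricting a long-range system to a box creates boundary charges, which are usually removed by a delicate screening procedure. We restrict to intervals of \emph{labels} instead. The key is the identity
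\[
\cW(\P)=\sum_{j\ge1}\IE\,\varphi\Big(\frac{x_j-x_0}{j}\Big),\qquad\varphi(s)=s-1-\log s ,
\]
under the Palm measure. Every term is non-negative and convex in the particle positions. Keeping the terms inside a window of labels gives a convex Hamiltonian whose expectation per particle is at most $\cW$, so no screening is needed. Its Langevin dynamics is \eqref{eq:dyson} with an extra constant drift, which does not affect the gaps in the bulk. The finite-dimensional EVI then passes to the limit by lower semicontinuity.

For Theorem \ref{thm:rate} we test the EVI with a law $\R$ that resembles $\Sine$ below scale $t$ and copies $\P$ above it. Theorem \ref{thm:ergodic} combines the $L^2$ dissipation of positions with an $L^1$ contraction of gaps.

\subsection{Connection to the literature}

The infinite Dyson model in equilibrium was constructed by Dirichlet forms, see \cite{Os} and the references there. The Dirichlet form of $\Sine$ was recently shown to be irreducible for all $\beta$ \cite{AS}. Suzuki \cite{Su1,Su2} proved curvature bounds and EVIs for the relative entropy with respect to the equilibrium law, with distances that are not normalised by volume. That entropy is infinite for all other stationary laws, so these results concern a different regime.

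Out of equilibrium, Tsai \cite{Ts} solved the infinite equation for $\beta\ge1$ and initial data with polynomially small discrepancies. His approach was extended by Assiotis and Li \cite{AL}. The comparison of gaps in Lemma \ref{lem:comp} and the use of monotone limits are Tsai's ideas. We add the observation that stationarity replaces all quantitative assumptions.

To our knowledge, relaxation of the infinite system from singular initial laws was known only in the determinantal case $\beta=2$, without a rate for the free energy. It was proved from the lattice in \cite{KT} and from symmetric configurations with power-law counting function in \cite{AL}. For finitely many particles, local relaxation from regular initial data is central to proofs of universality, see \cite{LSY}. The scheme of our proof of Theorem \ref{thm:ergodic} goes back to Liggett's coupling method for conservative attractive systems \cite{Li}.

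The free energy of the log-gas was introduced in \cite{LS}, where $\Sine$ is shown to be a minimiser. Uniqueness of the minimiser is the main result of \cite{EHL}, so the static parts of Theorems \ref{thm:rate} and \ref{thm:ergodic} are new proofs of known facts, for the form \eqref{eq:energy} of the energy. Convexity in the distances $x_j-x_0$ was used for periodic configurations in \cite{SS,Le15}. Huesmann and M\"uller \cite{HM} study a metric on gap sequences. They obtain gradient flows in that metric for short-range interactions, and convexity along certain interpolations for the log-gas. For lattice spin systems, a gradient flow of the specific free energy is constructed in \cite{HL}.

\subsection{Structure of the paper}

Section \ref{sec:line} expresses distance, entropy and energy through gaps. Section \ref{sec:constr} constructs the semigroup and contains two approximations by circular ensembles. The EVI is proved in Section \ref{sec:EVI}, and its consequences in Section \ref{sec:cons}. We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $\beta$.

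\section{Stationary point processes on the line}\label{sec:line}

\subsection{Distance and entropy}

Palm inversion identifies $\cP$ with the stationary laws of non-negative sequences $(g_i)$ whose ergodic averages equal one, see \cite[Section 13.3]{DVJ}. At a multiple point, the label $0$ is chosen uniformly. Expectations of labelled quantities are always Palm expectations. We put $d_j=x_j-x_0$, so that $\IE d_j=j$.

Let $\gamma$ be the standard exponential law. By \cite{HM},
\begin{equation}\label{eq:gapent}
\cE(\P)=\sup_{n}\frac1n\ent\big(\mathrm{law}(g_0,\dots,g_{n-1})\,\big|\,\gamma^{\otimes n}\big).
\end{equation}
Both sides are infinite if there are multiple points. We use the following facts from \cite[Sections 2.3 and 3.1]{EHJM}. The functionals $\W_2$ and $\cE$ are weakly lower semicontinuous, and a finite distance between point processes is attained by a stationary matching.

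\begin{lem}\label{lem:W}
Let $\P,\R\in\cP$.
\begin{enumerate}
\item $\W_2^2(\P,\R)$ is the minimum of $\IE u_0^2$ over all stationary sequences $(g_i,g_i',u_i)$ such that $g,g'$ are gap sequences of $\P,\R$ and $g_i'-g_i=u_{i+1}-u_i$.
\item Let $x^n,y^n$ be random vectors in $\IR^{n+1}$. Suppose that their gaps, seen from a uniformly chosen label, converge in law to the gap sequences of $\P$ and $\R$. Then $\W_2^2(\P,\R)\le\liminf_n n^{-1}\IE|x^n-y^n|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Given such a sequence, Palm inversion of the pairs $(x_i,x_i+u_i)$ gives a stationary matching with first marginal $\P$ and cost $\IE u_0^2$. By the mass transport principle its second marginal has gap sequence $g'$, so it is $\R$.

Conversely, an optimal matching is monotone. Otherwise one could uncross a stationary family of disjoint crossing pairs of positive intensity and lower the cost. A monotone matching preserves the order of the labels, so its Palm version is a sequence of the stated form.

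(2) Put $u=y^n-x^n$. If the lower limit is finite, the triples formed by the two gap sequences and $u$, seen from a uniform label, are tight along a subsequence realising it. Every limit point is stationary and admissible in (1). Fatou's lemma bounds its cost.
\end{proof}

\subsection{The energy as a sum of convex terms}

Put $e_j=e_j(\P)=\IE\varphi(d_j/j)=-\IE\log(d_j/j)\ge0$.

\begin{prop}\label{prop:energy}
For $\P\in\cP$ we have $\cW(\P)=\sum_{j\ge1}e_j$. If this is finite, then $\IE g_0^2<\infty$ and $je_j\to0$.
\end{prop}

\begin{proof}
The number of labels $i$ with $x_i,x_{i+j}\in[0,r]$ is $(N_r-j)_+$. Campbell's formula gives $\IE(r-d_j)_+=\IE(N_r-j)_+$. Since $\IE d_j=j$ and $\IE N_r=r$, also $\IE(d_j-r)_+=\IE(j-N_r)_+$. Taylor's formula reads
\[
\varphi(d/j)=\int_0^j\frac{(r-d)_+}{r^2}\,dr+\int_j^\infty\frac{(d-r)_+}{r^2}\,dr .
\]
Therefore
\[
\sum_{j\ge1}e_j=\int_0^\infty\IE\Big[\sum_{j>r}(N_r-j)_++\sum_{1\le j<r}(j-N_r)_+\Big]\frac{dr}{r^2}.
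\]
For non-integer $r$ and $m=\lfloor r\rfloor$, the bracket equals $\frac12(N_r-m)(N_r-m-1)$. Its expectation is $\frac12(V_\P(r)-V_\Lat(r))$, which proves the identity.

Next, $\IE g_0^2=2\int_0^\infty\IP(N_r=0)\,dr\le2+2\int_1^\infty V_\P(r)r^{-2}dr$. Finally, convexity of $\varphi$ gives $je_j\le ae_a+(j-a)e_{j-a}$. Averaging over $j/3\le a\le2j/3$ yields $je_j\lesssim\sum_{a\ge j/3}e_a\to0$.
\end{proof}

\subsection{Circular ensembles}

For $n$ angles $\theta_k$ put
\[
U_n(\theta)=-\sum_{k<l}\log|e^{\mathrm i\theta_k}-e^{\mathrm i\theta_l}|+\frac n2\log n .
\]
This vanishes for equally spaced angles. Let $\P_\theta$ be the uniformly shifted $n$-periodic configuration with points $n\theta_k/2\pi$. In $\sum_je_j(\P_\theta)$, group together all distances that correspond to the same pair of angles. Euler's product for the sine then gives
\begin{equation}\label{eq:periodic}
\cW(\P_\theta)=U_n(\theta)/n .
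\end{equation}

The circular ensemble $\CBE_n$ has density proportional to $e^{-\beta U_n}$ with respect to the uniform law $\lambda_n$ of $n$ angles. Let $V_n$ be the number variance of the associated $n$-periodic process of unit intensity. We use four known results.
\begin{enumerate}
\item[(C1)] $\int\prod_{k<l}|e^{\mathrm i\theta_k}-e^{\mathrm i\theta_l}|^\beta d\lambda_n=\Gamma(1+\beta n/2)/\Gamma(1+\beta/2)^n$, see \cite[Chapter 4]{Fo}. By Stirling's formula,
\[
F_n:=-\log\int e^{-\beta U_n}d\lambda_n=nf_\beta+O(\log(2+n)).
\]
By the Gibbs variational principle, $F_n$ is the minimum of $\ent(\mu|\lambda_n)+\beta\int U_n\,d\mu$, attained at $\mu=\CBE_n$.
\item[(C2)] $V_n(r)\lesssim\log(2+\min(r,n))$, uniformly in $n$ and $r$ \cite{NV}.
\item[(C3)] These periodic processes converge weakly to $\Sine$ as $n\to\infty$ \cite{KS,Na}.
\item[(C4)] Under $\Sine$, $(N_r-r)/\sqrt{\log r}$ converges to a non-degenerate Gaussian law \cite{KVV}.
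\end{enumerate}

\section{Constructions and approximations}\label{sec:constr}

\subsection{Finite systems}

By \cite{CL}, equation \eqref{eq:dyson} has a unique strong ordered solution for every $\beta>0$ and every ordered initial condition, and the inverse gaps are locally integrable in time. The same holds with an additional constant drift.

Write $b_i$ for the drift in \eqref{eq:dyson}; it depends only on the gaps. We consider the finite gap equation with additional locally integrable drifts $h_i$,
\begin{equation}\label{eq:gapsI}
dg_i=(b_{i+1}-b_i+h_i)\,dt+\sqrt2\,d(B_{i+1}-B_i),\qquad i,i+1\in I .
\end{equation}

\begin{lem}\label{lem:comp}
Let $g,\tilde g$ solve \eqref{eq:gapsI} with the same Brownian motions and drifts $h,\tilde h$. Then
\[
\sum_i(g_i-\tilde g_i)_+(t)\le\sum_i(g_i-\tilde g_i)_+(0)+\int_0^t\sum_i(h_i-\tilde h_i)_+\,ds .
\]
If $x,\tilde x$ solve \eqref{eq:dyson} with the same Brownian motions and $u=x-\tilde x$, then for a.e.\ $t$
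\begin{equation}\label{eq:diss}
\frac d{dt}|u|^2=-2\beta\sum_{i<j}\frac{(u_i-u_j)^2}{(x_j-x_i)(\tilde x_j-\tilde x_i)} .
\end{equation}
\end{lem}

\begin{proof}
At almost every time all gaps are positive, and
\[
b_i(x)-b_i(\tilde x)=\sum_{j\ne i}c_{ij}(u_j-u_i),\qquad c_{ij}=\frac{\beta}{(x_i-x_j)(\tilde x_i-\tilde x_j)}=c_{ji}>0 .
\]
This gives \eqref{eq:diss}.

The difference $w=g-\tilde g$ is absolutely continuous, and $\dot w=Mw+h-\tilde h$ with
\[
M_{ik}=\sum_{j>k}(c_{i+1,j}-c_{ij})\quad(k>i),\qquad M_{ik}=\sum_{j\le k}(c_{ij}-c_{i+1,j})\quad(k<i).
\]
These entries are non-negative because the particles are ordered. If $p$ and $q$ are the first and last labels, then $\sum_i(Mw)_i$ telescopes and
\[
\sum_iM_{ik}=-\sum_{j\le k}c_{qj}-\sum_{j>k}c_{pj}\le0 .
\]
Hence $\sum_{i:\,w_i>0}(Mw)_i\le0$, and the first claim follows.
\end{proof}

\subsection{The semigroup}

If $I\subset J$, the gaps $g^J$ solve \eqref{eq:gapsI} on $I$ with
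\[
h_i=-\beta\sum_{j\in J\setminus I}\frac{g_i}{(x_{i+1}-x_j)(x_i-x_j)}\le0 .
\]
Lemma \ref{lem:comp} gives $g^J\le g^I$. So $g=\lim_{I\uparrow\IZ}g^I$ exists, and it is a shift-equivariant function of $(g(0),B)$.

\begin{prop}\label{prop:limit}
Let $\P\in\cP$ and $I_n=\{0,\dots,n\}$. For each $t$, the ergodic averages of $g(t)$ equal one, and
\begin{equation}\label{eq:bulk}
\frac1n\sum_{i=0}^{n-1}\IE\big|g_i^{I_n}(t)-g_i(t)\big|\to0 .
\end{equation}
If $g,g'$ start from jointly stationary gap sequences of laws in $\cP$ and use the same Brownian motions, then $\IE|g_0(t)-g_0'(t)|$ is non-increasing in $t$. Moreover, $\Semi_{s+t}=\Semi_t\Semi_s$.
\end{prop}

\begin{proof}
Let $\ell_n=\sum_ig_i^{I_n}(t)$ be the length of the finite system. Its drift is non-negative, so $\IE\ell_n\ge n$.

For an upper bound, let $y$ solve \eqref{eq:dyson} from $y(0)=0$. It\^o's formula gives $\IE\sum_i y_i^2\lesssim n^2t$, and then $\IE\sum_i y_i^4\lesssim n^3t^2$. By Lemma \ref{lem:comp},
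\[
\IE\ell_n\le n+2\,\IE\max_i|y_i(t)|\le n+Cn^{3/4}\sqrt t .
\]
Since $g\le g^{I_n}$, this shows $\IE g_0(t)\le1$.

For the converse put $m_k=\IE g_0^{\{-k,\dots,k+1\}}(t)$, which decreases to $\IE g_0(t)$. By monotonicity and stationarity,
\[
n\le\IE\ell_n\le\sum_{i=0}^{n-1}m_{\min(i,\,n-1-i)} .
\]
Hence $\IE g_0(t)=1$. The left-hand side of \eqref{eq:bulk} equals $\IE\ell_n/n-1$, so it tends to zero.

If $g(0)$ is ergodic, then so are $(g(0),B)$ and $g(t)$. The claim about ergodic averages follows by ergodic decomposition.

Lemma \ref{lem:comp} shows that $\sum_i|g_i^{I_n}-g_i'^{\,I_n}|$ is non-increasing in time. Dividing by $n$ and using \eqref{eq:bulk} gives the contraction. Apply the same argument to $g^{I_n}$ and to the finite system restarted at time $s$ from $g(s)$. It shows that $g(s+t)$ is the evolution of $g(s)$ driven by the increments of $B$ after time $s$. This is the semigroup property.
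\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
It remains to verify \eqref{eq:gaps} and uniqueness. We may assume that $g(0)$ is ergodic. Fix a time horizon $T$.

\emph{Step 1: many gaps stay open.} The drift of $g^I_i$ is at most $2\beta/g_i^I$. Consider the last time in $[s,t]$ at which this gap is at most $\max(g_i^I(s),1/4)$, and then let $I\uparrow\IZ$. We obtain
\begin{equation}\label{eq:open}
g_i(t)\le\max\big(g_i(s),\tfrac14\big)+8\beta(t-s)+\sqrt2\,\operatorname{osc}_{[s,t]}(B_{i+1}-B_i).
\end{equation}
In particular, the variables $g_0(t)$, $t\le T$, are uniformly integrable. They have mean one, so $\IP(g_0(t)>1/2)\ge c>0$ for all $t\le T$.

Choose $\delta>0$ such that the last two terms in \eqref{eq:open}, taken over an interval of length $\delta$, have sum less than $1/4$ with probability at least $1-c/2$. Fix an interval $\Delta\subset[0,T]$ of length $\delta$, with right endpoint $t$. Call a label $m$ \emph{open} if $g_m(t)>1/2$ and the event just described holds for $m$ on $\Delta$. By \eqref{eq:open}, an open label satisfies $g_m^I\ge g_m>1/4$ throughout $\Delta$, for all $I$. By the ergodic theorem, open labels have positive density in both directions.

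\emph{Step 2: passing to the limit.} Take open labels $m<m'$, put $J=\{m+1,\dots,m'\}$ and let $I\supset J$. During $\Delta$, a particle $j\in I\setminus J$ stays at distance at least $c'\operatorname{dist}(j,J)$ from the particles of $J$. Here $c'>0$ is random but independent of $I$. The length of the block $J$ is at most $\sup_\Delta\sum_i g_i^J$. So the contribution of $j$ to the drift of a difference $x_b-x_a$, $a,b\in J$, is at most $C'\operatorname{dist}(j,J)^{-2}$, uniformly in $I$.

The forces within $J$ contribute $2\beta\sum_{a<b}(b-a)/(x_b-x_a)$ to the drift of $\sum_{a<b}(x_b-x_a)$, where $a,b\in J$. The latter sum is bounded on $\Delta$ uniformly in $I$, and so are the noise and the outer forces. Hence $\int_\Delta(x_b-x_a)^{-1}ds$ is bounded uniformly in $I$.

We can now let $I\uparrow\IZ$ in the integrated equation for $g_i^I$, where $i,i+1\in J$. Monotone convergence applies to each term $1/(x_b-x_a)$ within $J$, and dominated convergence to the outer terms. Every gap lies in such a block, and finitely many intervals $\Delta$ cover $[0,T]$. So $g$ is continuous and solves \eqref{eq:gaps}.

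\emph{Step 3: uniqueness.} Another solution $\tilde g$ solves \eqref{eq:gapsI} on each $I$ with $\tilde h\le0$. Thus $\tilde g\le g^I$ for all $I$, and so $\tilde g\le g$. If the means agree, then $\tilde g=g$.
\end{proof}

\subsection{Periodisation}

Wrapping a window of labels around a circle gives a lower bound for the free energy.

\begin{prop}\label{prop:lower}
$\cF(\P)\ge f_\beta$ for all $\P\in\cP$.
\end{prop}

\begin{proof}
Assume $\cF(\P)<\infty$. For $0\le i\le j<n$ put $s_{ij}=(x_j-x_i)/d_n$, and let $\theta_i=2\pi s_{0i}$. Under $\gamma^{\otimes n}$ the normalised gaps $g_i/d_n$ are uniform on the simplex, as are the cyclic gaps under $\lambda_n$. Rotate $\theta$ uniformly and label its points at random. By \eqref{eq:gapent} and data processing, the resulting law has entropy at most $n\cE(\P)$ relative to $\lambda_n$. By (C1), it suffices to show
\begin{equation}\label{eq:perclaim}
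\IE U_n(\theta)\le n\cW(\P)+o(n).
\end{equation}

Write $-\log\sin\pi s=-\log s-\log(1-s)+k(s)$. The function $k$ is smooth on $[0,1]$ and $k(1-s)=k(s)$. With $\sigma_{ij}=(j-i)/n$,
\[
U_n(\theta)=-\sum_{i<j}\log\frac{s_{ij}}{\sigma_{ij}}-\sum_{i<j}\log\frac{1-s_{ij}}{1-\sigma_{ij}}+\sum_{i<j}\big(k(s_{ij})-k(\sigma_{ij})\big).
\]
We treat the three sums in turn.

Since $\IE\log(d_n/n)\le0$, the first has expectation at most $\sum_{i<j}e_{j-i}\le n\cW(\P)$.

In the second put $a=i$ and $b=n-j$, so that $(1-s_{ij})d_n=(x_a-x_0)+(x_n-x_{n-b})$. By convexity of $\varphi$, the expectation of the $(i,j)$ term is at most $(ae_a+be_b)/(a+b)$. The total is therefore at most
\[
2\sum_{1\le a\le n}ae_a\big(1+\log(n/a)\big).
\]
This is $o(n)$ by dominated convergence, because $\sum_a e_a<\infty$.

The third is half the sum over all arcs between two of the points. For each $m$, the $n$ arcs spanning $m$ gaps have mean relative length exactly $m/n$. So the linear terms in the Taylor expansion of $k$ cancel, and the sum is at most $C\sum_{i<j}(s_{ij}-\sigma_{ij})^2$. Now
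\[
|s_{ij}-\sigma_{ij}|\le\min\Big(1,\frac{|x_j-x_i-(j-i)|+|d_n-n|}{n}\Big),
\]
and $\min(1,(d-m)^2/n^2)\lesssim(m/n)\varphi(d/m)$ for $1\le m\le n$ and $d\ge0$. Hence the expectation of the third sum is at most $C\sum_{m\le n}(me_m+ne_n)$. This is $o(n)$ by Proposition \ref{prop:energy}, and \eqref{eq:perclaim} follows.
\end{proof}

\subsection{Modification}

Let $\xi\sim\P\in\cP$ and $L\ge2$. Cut the line into cells of length $L$, with an independent uniform offset. If a cell contains $n$ points of $\xi$, replace them by an independent sample of $\CBE_n$, identifying the cell with the circle. The resulting law $\R_L$ belongs to $\cP$. Put
\[
T(L)=\int_L^\infty V_\P(r)\,r^{-2}\,dr .
\]

\begin{prop}\label{prop:mod}
If $T(L)<\infty$, then
\[
\cF(\R_L)-f_\beta\lesssim\frac{\log^2L}{L}+T(L),\qquad\W_2^2(\P,\R_L)\lesssim\log L+L\,T(L).
\]
\end{prop}

\begin{proof}
Write $V=V_\P$. Stationarity gives $\sqrt{V(s)}\le\sqrt{V(r)}+\sqrt{V(r+s)}$. Averaging over $r\in[\ell,2\ell]$ yields
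\begin{equation}\label{eq:supV}
\sup_{s\le\ell}V(s)\lesssim\frac1\ell\int_\ell^{3\ell}V(r)\,dr\lesssim\ell\,T(\ell).
\end{equation}
Let $n$ be the number of points in a cell and $\rho=n/L$. Then $\IE\rho=1$ and $\IE(\rho-1)^2=V(L)/L^2\lesssim T(L)/L$. By Jensen's inequality, $\IE\log(2+n)\lesssim\log L$.

\emph{Step 1: the distance.} We transport within each cell. Consider $n\geq 1$ points in $[0,L]$ with counting function $N(s)$. The quadratic cost of transporting them to the uniform measure of density $\rho$ is
\[
\rho^{-1}\int_0^L(N(s)-\rho s)^2\,ds .
\]
We use this on the event $\rho\ge1/2$. For the old points the expectation is at most $CL\sup_{s\le L}V(s)$. For the new points it is at most $CL\log L$, by (C2). The event $\rho<1/2$ has probability at most $4V(L)/L^2$, and on it the cost between old and new points is at most $L^3$. Dividing by $L$ and using \eqref{eq:supV} gives the bound on $\W_2^2$.

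\emph{Step 2: the entropy.} Given the offset and the numbers of points, the cells are independent. The entropy of one cell relative to $\Poi$ is
\[
\ent(\CBE_n|\lambda_n)-\log\frac{e^{-L}L^n}{n!}\le\ent(\CBE_n|\lambda_n)+L(\rho\log\rho-\rho+1)+C\log(2+n).
\]
Relative entropy is convex, and $\rho\log\rho-\rho+1\le(\rho-1)^2$. Therefore
\begin{equation}\label{eq:modent}
\cE(\R_L)\le\frac1L\IE\,\ent(\CBE_n|\lambda_n)+C\,\frac{\log L+T(L)}{L}.
\end{equation}

\emph{Step 3: the energy.} Condition again on the offset and the numbers of points. Let $\rho(s)$ be the density of the cell containing $s$. By rotation invariance of $\CBE_n$, the conditional mean of $N_r$ is $\int_0^r\rho(s)\,ds$. Thus $V_{\R_L}=A+D$, where $A(r)=\IE(\int_0^r\rho(s)\,ds-r)^2$ and $D(r)$ is the expected conditional variance.

For $r\le L$ we have $A(r)\le r^2V(L)/L^2$. For $r>L$, the quantity $\int_0^r\rho(s)\,ds-r$ is a convex combination of discrepancies of $\xi$ in unions of consecutive cells of total length at most $3r$. So $A(r)\le\sup_{s\le3r}V(s)$. With \eqref{eq:supV} and Fubini's theorem,
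\[
\int_0^\infty A(r)\,r^{-2}\,dr\lesssim T(L).
\]

We compare $D$ with $v(r)=\IE V_n(\rho r)$, where $V_0=0$. Let $r\le L$. With probability $1-r/L$ the interval $[0,r]$ lies in one cell and contributes $v(r)$. Otherwise it is split into pieces of lengths $r_1,r_2$ and contributes $v(r_1)+v(r_2)$. By (C2) this is at most $C\log(2+r)$. It is also at most $v(r)+2r_1r_2\IE\rho^2$, since the covariance of two non-negative variables is at least minus the product of their means. Hence
\[
D(r)\le v(r)+C\,\frac rL\min\big(r^2\IE\rho^2,\log(2+r)\big),\qquad r\le L .
\]
For $r>L$ only the two extreme cells contribute, and $D(r)\lesssim\log L$. Altogether,
\begin{equation}\label{eq:modW}
\cW(\R_L)\le\frac12\int_0^\infty\frac{v(r)-V_\Lat(r)}{r^2}\,dr+C\Big(\frac{\log^2L}{L}+T(L)\Big).
\end{equation}

Since $\IE\rho=1$,
\[
v(r)-V_\Lat(r)=\IE\big[V_n(\rho r)-V_\Lat(\rho r)\big]+\IE\big[V_\Lat(\rho r)-\rho V_\Lat(r)\big].
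\]
By scaling and \eqref{eq:periodic}, the first term contributes $L^{-1}\IE\int U_n\,d\CBE_n$ to the right-hand side of \eqref{eq:modW}. For the second put $G(r)=V_\Lat(r)/r$, so that $|G(r)-\mathbf 1_{r<1}|\le\min(r,1/r)$. By Frullani's formula its contribution is
\[
\frac12\IE\Big[\rho\int_0^\infty\big(G(\rho r)-G(r)\big)\frac{dr}{r}\Big]=-\frac12\IE[\rho\log\rho]\le0 .
\]

Adding \eqref{eq:modent} to $\beta$ times \eqref{eq:modW}, the main terms combine to $L^{-1}\IE F_n$, with $F_0=0$. By (C1) this is at most $f_\beta+CL^{-1}\log L$.
\end{proof}

\section{Evolution Variational Inequality for the Dyson model}\label{sec:EVI}

\subsection{Finitely many points in a background}

On ordered vectors $x=(x_0,\dots,x_n)$ define
\[
H_n(x)=\beta\sum_{0\le i<j\le n}\varphi\Big(\frac{x_j-x_i}{j-i}\Big),
\]
and put $H_n=+\infty$ elsewhere. This function is convex, lower semicontinuous and invariant under translations. Moreover,
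\[
-\partial_iH_n=b_i-c_i,\qquad c_i=\beta\sum_{j\in I_n\setminus\{i\}}\frac1{i-j}.
\]
The constant drift $-c_i$ plays the role of the background. Let $\hat x$ solve $d\hat x=-\nabla H_n(\hat x)\,dt+\sqrt2\,dB$, starting from the gaps $g_0(0),\dots,g_{n-1}(0)$ of $\P$. Write $\hat g$ for its gaps.

We have $c_{i+1}-c_i=\beta\big(\frac1{i+1}+\frac1{n-i}\big)$. So Lemma \ref{lem:comp} gives
\[
\sum_i|\hat g_i(t)-g_i^{I_n}(t)|\le2\beta t(1+\log n).
\]
Together with \eqref{eq:bulk},
\begin{equation}\label{eq:hat}
\frac1n\sum_{i=0}^{n-1}\IE|\hat g_i(t)-g_i(t)|\to0 .
\end{equation}

Let $E_n=\{\sum_ix_i=0\}$. Its points are parametrised linearly by their gaps. The orthogonal projection of $\hat x$ onto $E_n$ is the Langevin diffusion of $H_n$ on $E_n$, and $e^{-H_n}$ is integrable there. Let $\mu_t$ be its law. For a law $\mu$ on $E_n$ put
\[
\Phi_n(\mu)=\ent\big(\text{law of the gaps}\,\big|\,\gamma^{\otimes n}\big)+\int H_n\,d\mu .
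\]
Up to an additive constant, the entropy of $\mu$ relative to $e^{-H_n}dx$ is $\Phi_n(\mu)-\int(x_n-x_0)\,d\mu$.

The Langevin diffusion of a convex lower semicontinuous potential satisfies the EVI for this relative entropy, see \cite[Theorem 11.2.8]{AGS} and \cite{ASZ}. The solution of \cite{CL} is this diffusion, as both are limits of the diffusions for the Moreau--Yosida approximations of $H_n$. Denote by $W$ the quadratic Wasserstein distance on $E_n$. If $\mu_0,\nu$ have finite second moments and $\Phi_n(\nu)<\infty$, we obtain
\begin{equation}\label{eq:EVIn}
W^2(\mu_t,\nu)+2t\Big[\Phi_n(\mu_t)-\int(x_n-x_0)\,d\mu_t\Big]\le W^2(\mu_0,\nu)+2t\Big[\Phi_n(\nu)-\int(x_n-x_0)\,d\nu\Big].
\end{equation}

\subsection{From finitely many points to the whole line}

\begin{proof}[Proof of Theorem \ref{thm:EVI}]
Let $(g,g',u)$ be optimal in Lemma \ref{lem:W}. Let $\nu$ be the law on $E_n$ with gaps $g'_0,\dots,g'_{n-1}$. The gaps $g'_i$ are square integrable by Proposition \ref{prop:energy}, and so are $g_i=g_i'-u_{i+1}+u_i$. Hence \eqref{eq:EVIn} applies.

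\emph{The right-hand side.} Projection onto $E_n$ is a contraction, so
\[
W^2(\mu_0,\nu)\le(n+1)\,\W_2^2(\P,\R).
\]
By \eqref{eq:gapent} and Proposition \ref{prop:energy},
\[
\Phi_n(\nu)\le n\cE(\R)+\beta\sum_{j=1}^n(n+1-j)\,e_j(\R)\le n\cF(\R).
\]
The length terms are $\int(x_n-x_0)\,d\nu=n$ and, by \eqref{eq:hat}, $\int(x_n-x_0)\,d\mu_t=n+o(n)$. They cancel up to $o(n)$.

\emph{The left-hand side.} By \eqref{eq:hat}, the gaps under $\mu_t$, seen from a uniform label, converge in law to the gap sequence of $\Semi_t\P$. Lemma \ref{lem:W}(2), applied to optimal couplings, gives
\[
\liminf_n n^{-1}W^2(\mu_t,\nu)\ge\W_2^2(\Semi_t\P,\R).
\]
The function $\varphi$ is non-negative and lower semicontinuous. Fatou's lemma and Proposition \ref{prop:energy} give
\[
\liminf_nn^{-1}\int H_n\,d\mu_t\ge\beta\,\cW(\Semi_t\P).
\]
For the entropy, fix $m$ and take $\lfloor n/m\rfloor$ disjoint blocks of $m$ consecutive gaps. Let $\pi_n$ be the average of their laws. Superadditivity and convexity of the relative entropy give
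\[
\ent\big(\mathrm{law}(\hat g(t))\,\big|\,\gamma^{\otimes n}\big)\ge\lfloor n/m\rfloor\,\ent(\pi_n|\gamma^{\otimes m}).
\]
By \eqref{eq:hat}, $\pi_n$ converges to the law of $m$ consecutive gaps of $\Semi_t\P$. Use lower semicontinuity, take the supremum over $m$ and apply \eqref{eq:gapent}. Together with the energy bound this yields
\[
\liminf_nn^{-1}\Phi_n(\mu_t)\ge\cF(\Semi_t\P).
\]

Dividing \eqref{eq:EVIn} by $n$ and letting $n\to\infty$, we arrive at
\[
\W_2^2(\Semi_t\P,\R)+2t\,\cF(\Semi_t\P)\le\W_2^2(\P,\R)+2t\,\cF(\R).\qedhere
\]
\end{proof}

\section{Consequences}\label{sec:cons}

\subsection{Contraction and convexity}

Taking $\R=\P$ in \eqref{eq:EVI} gives, whenever $\cF(\P)<\infty$,
\begin{equation}\label{eq:step}
\W_2^2(\Semi_t\P,\P)\le2t\big[\cF(\P)-\cF(\Semi_t\P)\big].
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:convex}]
(1) Monotonicity follows from \eqref{eq:step} and the semigroup property. For the contraction, start \eqref{eq:dyson} on $I_n$ from $x$ and from $x+u$, with $u$ optimal in Lemma \ref{lem:W}. By \eqref{eq:diss}, the expected squared distance at time $t$ is at most $(n+1)\W_2^2(\P,\R)$. Conclude by \eqref{eq:bulk} and Lemma \ref{lem:W}(2).

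(2) The geodesic has gap sequences $(1-s)g+sg'$, $s\in[0,1]$. Along it $\cW$ is convex by Proposition \ref{prop:energy}, and $\cE$ is convex by \cite[Theorem 1.3]{EHJM}. The HWI inequality follows by letting $s\to0$ in the convexity inequality.
\end{proof}

\subsection{Decay of the free energy}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Apply Proposition \ref{prop:mod} to $\P=\Lat$ with integer $L$. Then $\R_L$ consists of independent copies of $\CBE_L$, and $\cF(\R_L)\le f_\beta+o(1)$ as $L\to\infty$. By (C3), $\R_L\to\Sine$ weakly. The entropy is lower semicontinuous. So is \eqref{eq:energy} on laws of unit intensity, by Fatou's lemma. Hence $\cF(\Sine)\le f_\beta$.

The variance of $\lim_r N_r/r$ is at most $V_{\Sine}(r)/r^2$ for every $r$. As $\cW(\Sine)<\infty$, it vanishes, so $\Sine\in\cP$. Proposition \ref{prop:lower} now shows $\cF(\Sine)=f_\beta=\min_\cP\cF$.

Next let $\P\in\cP$ and $t\ge2$, and assume $T(t)<\infty$. Use \eqref{eq:EVI} with the modification $\R=\R_t$ of $\P$ at scale $L=t$. By Proposition \ref{prop:mod},
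\[
\cF(\Semi_t\P)-f_\beta\le\cF(\R_t)-f_\beta+\frac{\W_2^2(\P,\R_t)}{2t}\lesssim\frac{\log^2t}{t}+T(t).
\]
This is \eqref{eq:rate}.

It remains to prove the last claim. Put $\Delta(t)=\cF(\Semi_t\Lat)-f_\beta$. By \eqref{eq:step}, $\W_2^2(\Semi_{2t}\Lat,\Semi_t\Lat)\le2t\Delta(t)$. Also $\W_2(\Lat,\Semi_2\Lat)<\infty$, by \eqref{eq:EVI} with $\R=\R_2$ and the triangle inequality. Suppose that $\Delta(t)=O(t^{-1}(\log t)^{-2-\varepsilon})$. Then $\sum_k(2^k\Delta(2^k))^{1/2}<\infty$, and so
\[
\sup_k\W_2(\Lat,\Semi_{2^k}\Lat)<\infty .
\]
Theorem \ref{thm:ergodic}, whose proof below uses only the first assertion of the present theorem, gives $\Semi_t\Lat\to\Sine$. By lower semicontinuity, $\W_2(\Lat,\Sine)<\infty$.

In a stationary matching of finite cost, the number of pairs that straddle a given point has finite mean. Hence $N_r-r$ would be bounded in $L^1$ under $\Sine$, contradicting (C4).
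\end{proof}

\subsection{Convergence from arbitrary initial laws}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
By \eqref{eq:step}, every minimiser of $\cF$ is invariant. In particular, $g'(t)$ is the gap sequence of $\Sine$ for all $t$. By Proposition \ref{prop:limit}, it suffices to show $\liminf_{t\to\infty}\IE|g_0(t)-g_0'(t)|=0$.

\emph{Step 1: reduction to bounded displacements.} Split the labels into blocks of $L$ consecutive gaps, with an independent uniform offset. Rescale the gaps of $g(0)$ in each block so that they sum to $L$; if they all vanish, set them equal to one. Call the result $a(0)$. Define $a'(0)$ from $g'(0)$ in the same way, with the same blocks. These are gap sequences of laws in $\cP$. Let $a,a'$ evolve with the same Brownian motions as $g,g'$.

By Proposition \ref{prop:limit} and the $L^1$ ergodic theorem, for all $t$
\begin{equation}\label{eq:epsL}
\IE|a_0(t)-g_0(t)|+\IE|a_0'(t)-g_0'(t)|\le\varepsilon_L:=\IE|d_L/L-1|+\IE|d_L'/L-1| ,
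\end{equation}
and $\varepsilon_L\to0$. Here $d_L,d_L'$ are the initial block lengths. The configurations with gaps $a(0)$ and $a'(0)$ can be placed so that the endpoints of all blocks coincide. Particles with the same label are then at distance at most $L$.

\emph{Step 2: dissipation.} Apply \eqref{eq:diss} on $I_n$ and keep only the nearest-neighbour terms. They dominate the bounded Lipschitz function $\chi(p,q)=(p-q)^2/(1+p+q)^2$ of the two gaps. Divide by $n$ and use \eqref{eq:bulk} and Fatou's lemma to obtain
\[
2\beta\int_0^\infty\IE\,\chi\big(a_0(t),a_0'(t)\big)\,dt\le L^2 .
\]
Both gaps have mean one, so their laws are tight. Hence $a_0(t_k)-a_0'(t_k)\to0$ in probability along some sequence $t_k\to\infty$.

\emph{Step 3: conclusion.} Since $(a_0'-a_0)_+\le a_0'$,
\[
(a_0'-a_0)_+\le|a_0'-g_0'|+\min\big(g_0',(a_0'-a_0)_+\big).
\]
The law of $g_0'(t)$ is integrable and does not depend on $t$. So the last term tends to zero in $L^1$ along $t_k$. The means of $a_0$ and $a_0'$ agree, whence $\IE|a_0-a_0'|=2\,\IE(a_0'-a_0)_+$. With \eqref{eq:epsL},
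\[
\liminf_{t\to\infty}\IE|g_0(t)-g_0'(t)|\le3\varepsilon_L .
\]
Let $L\to\infty$.

The gap sequence of $\Semi_t\P$ therefore converges in law to that of $\Sine$, with uniformly integrable gaps. By the Palm inversion formula, $\Semi_t\P\to\Sine$ weakly, see \cite[Section 2]{HM}. Consequently every invariant law in $\cP$, and hence every minimiser of $\cF$, equals $\Sine$.
\end{proof}

\section*{List of symbols}
\noindent
\begin{tabular}{ll}
$\cP$ & stationary point processes on $\IR$ with density one almost surely\\
$\Lat$, $\Poi$, $\Sine$ & shifted lattice, Poisson process, bulk limit of $\beta$-ensembles\\
$g_i$, $d_j$, $e_j$ & $x_{i+1}-x_i$, \ $x_j-x_0$, \ $\IE\varphi(d_j/j)$\\
$V_\P$, $T(L)$ & number variance, and $\int_L^\infty V_\P(r)r^{-2}dr$\\
$\cE$, $\cW$, $\cF$ & specific entropy, renormalised energy, free energy\\
$\W_2$, $\Semi_t$ & Wasserstein distance per unit length, Dyson semigroup
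\end{tabular}

\end{document}
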